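# Ordinary cohomology of Shimura varieties at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tilouine and Urban proved exact control and torsion-freeness in Hida theory for $\mathrm{GSp}_4$ over a totally real field. They assumed that the weight is regular and that $p$ avoids a finite set of primes defined by the torsion in integral cohomology. For the Borel-ordinary part we remove both assumptions, for all Shimura varieties of pre-abelian type that are quasi-split at $p$, without localizing at a Hecke ideal. The source is a vanishing theorem for torsion cohomology at an arbitrary compact level at $p$.

## 1. Results

Let $p$ be any prime, put $C=\mathbb C_p$, and fix $\mathbb C\cong C$. Let $G$ be a connected reductive $\mathbb Q$-group with centre $Z$, such that $G^{\rm ad}=G_1^{\rm ad}$ for a Shimura datum $(G_1,X_1)$ of Hodge type. Let $\mathcal D$ be a component of $X_1$, let $d=\dim_{\mathbb C}\mathcal D$, and let $G(\mathbb Q)_+$ be the stabilizer of $\mathcal D$. Fix a neat tame level $K^p$. For $K\subset G(\mathbb Q_p)$ compact open, put
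$$Y_K=G(\mathbb Q)_+\backslash \mathcal D\times G(\mathbb A_f)/K^pK .$$
Examples are $\mathrm{Sp}_{2g}$ and $\mathrm{GSp}_{2g}$ over a totally real field $F$. The case $g=2$ is that of [TU].

Let $\mathscr F$ be the Hodge–Tate flag variety of $(G_1,X_1)$ over $C$. It has dimension $d$. For $x\in\mathscr F$, let $\mathfrak p_x\subset\mathfrak g^{\rm ad}$ be its parabolic subalgebra and $\mathfrak n_x$ the nilradical. For a subalgebra $\mathfrak h$, put
$$\delta(\mathfrak h)=\dim\{(x,\xi):x\in\mathscr F,\ \xi\in\mathfrak h\cap\mathfrak n_x\}.$$

**Theorem A.** Let $H\subset G(\mathbb Q_p)$ be a compact subgroup, and let $\mathfrak h$ be the Lie algebra of the Zariski closure of its image in $G^{\rm ad}$. Let $\mathcal V$ be a local system of finite abelian $p$-groups on some $Y_{K_0}$ with $K_0\supset H$. Then
$$\varinjlim_{K\supset H}H^i_c(Y_K,\mathcal V)=0\qquad\text{for } i>\delta(\mathfrak h).$$
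If $\mathfrak h$ lies in a Borel subalgebra, then $\delta(\mathfrak h)=d$.

### Ordinary parts

Let $Q=M_QN$ be a parabolic subgroup of $G_{\mathbb Q_p}$, with opposite $M_Q\bar N$. Let $t\in M_Q(\mathbb Q_p)$ be central in $M_Q$, with $|\alpha(t)|<1$ for all roots $\alpha$ in $N$. Let $K=\bar N_0M_0N_0$ be a compact open subgroup with Iwahori decomposition, such that $tN_0t^{-1}\subset N_0$ and $t^{-1}\bar N_0t\subset\bar N_0$. Put $\bar N_c=t^{-c}\bar N_0t^c$ and $K(c)=\bar N_cM_0N_0$. Let $\mathcal Z\subset M_0$ be the closure of $Z(\mathbb Q)\cap K^pK$.

A *coefficient module* is a $\mathbb Z_p$-module with a continuous action of the monoid $\bigcup_{m\ge0}Kt^mK$, trivial on $\mathcal Z$. The subscript "ord" denotes the summand on which $U=[KtK]$ is invertible.

**Theorem B.** Let $\ell$ be the dimension of the full flag variety of $M_Q$, so that $\ell=0$ for a Borel subgroup. For every finite coefficient module $\mathcal V$,
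$$H^i_{\rm ord}(Y_K,\mathcal V)=0\quad(i<d-\ell),\qquad H^i_{c,\rm ord}(Y_K,\mathcal V)=0\quad(i>d+\ell).$$

Now let $Q=TN$ be a Borel subgroup and write $T_0=M_0$. In the symplectic examples one exists for every $p$. Let $E/\mathbb Q_p$ be a finite extension splitting $G$, with integers $\mathcal O$ and uniformizer $\varpi$.

The algebra $\Lambda=\mathcal O[[T_0/\mathcal Z]]$ is finite free over the Iwasawa algebra $\Lambda_1$ of an open subgroup $\mathbb Z_p^r$. For $\mathrm{GSp}_4/F$, the rank $r$ is $2[F:\mathbb Q]+1$ plus the Leopoldt defect. Put
$$\mathcal W^i=\varinjlim H^i_{\rm ord}(Y_{\bar N_cT'N_0},E/\mathcal O),$$
the limit being over open $T'\subset T_0$ and $c\gg0$. Define $\mathcal W^i_c$, $\mathcal W^i_\partial$ and $\mathcal W^i_!$ likewise, using compactly supported, boundary and interior cohomology.

Let $\mathbf M$ be the Pontryagin dual of $\mathcal W^d_!$. Let $\mathbf T$ be the commutative $\Lambda$-algebra generated by $U$ and the spherical Hecke operators at good primes. Let $\mathbf h$ be its image in $\operatorname{End}(\mathbf M)$. One may also adjoin the operators of other dominant elements of $T(\mathbb Q_p)$, normalized like $U$.

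An *arithmetic weight* is a character $\chi=\lambda\varepsilon:T_0/\mathcal Z\to\mathcal O^\times$, where $\varepsilon$ has finite order and $\lambda$ is the character on the $N$-coinvariants of an irreducible algebraic representation $V_\lambda$. No regularity is required. Rescale $t$ to act trivially on those coinvariants. Let $\mathcal V_\chi\subset V_\lambda\otimes\varepsilon$ be a lattice that is a coefficient module at some level $K(c)$. We omit this level from the notation.

**Theorem C.** For every $p$ and every arithmetic weight $\chi$ the following hold.

1. *Exact control.* We have $\mathcal W^i=0$ for $i<d$, the dual of $\mathcal W^d$ is finite over $\Lambda$, and
$$H^d_{\rm ord}(\mathcal V_\chi\otimes E/\mathcal O)\cong\mathcal W^d[\chi].$$
2. *No torsion.* The module $H^d_{\rm ord}(\mathcal V_\chi)$ is $\mathcal O$-free, and $H^d_{!,\rm ord}(\mathcal V_\chi)\to H^d_{!,\rm ord}(\mathcal V_\chi/\varpi^n)$ is onto.
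3. *Families.* Both $\mathbf M$ and $\mathbf h$ are finite and torsion-free over $\Lambda_1$. Every eigensystem in $H^d_{!,\rm ord}(\mathcal V_\chi)$ or $H^d_{!,\rm ord}(\mathcal V_\chi/\varpi)$ is a specialization of a family $\mathbf h\to\mathbf J$, where $\mathbf J$ is a domain containing $\Lambda_1$ and finite over it. Every specialization of the family at an arithmetic weight $\chi'$ occurs in $H^d_{\rm ord}(\mathcal V_{\chi'})\otimes\bar E$.
4. *Freeness.* Let $\mathfrak a$ be a maximal ideal of $\mathbf T$ such that the duals of all $\mathcal W^i_{\partial,\mathfrak a}$ are $\Lambda$-projective, for instance zero. Then $\mathbf M_{\mathfrak a}$ is $\Lambda$-projective, and exact control holds for interior cohomology localized at $\mathfrak a$.

The hypothesis of (4) is automatic when $Y_K$ is compact.

### Previous results and what is new

- Tilouine–Urban [TU, Theorems 0.1, 3.3, 6.2, Corollaries 6.4–6.7] prove such statements for $g=2$. They need regular weight and odd $p$ outside a finite set depending on the level and weight.
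- Mokrane–Tilouine [MT] treat $\mathrm{GSp}_{2g}/\mathbb Q$, for large residual image and $p$ large relative to the weight. Lan–Suh [LS] prove torsion vanishing in PEL cases at good primes, for sufficiently regular $p$-small weights.
- Caraiani–Scholze [CS17, CS24] prove torsion vanishing after localizing at a *generic* maximal ideal. After work of Koshikawa, Caraiani–Tamiozzo, Hamann–Lee and others, Yang–Zhu [YZ] extended this to abelian type. Sheth [Sh] deduced localized exact control for Hilbert modular varieties.
- Without localization, the strongest result I know is that of Caraiani–Gulotta–Johansson [CGJ], building on [CGH+]. It is Theorem A with constant coefficients, for $G$ of Hodge type **split at $p$** and $H$ **unipotent**. They deduce that the dual of $\mathcal W^i$ has codimension at least $d-i$.
- For related results with rational or coherent coefficients, see [Ur, Hi, Pi, BP, LP].

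Theorem A allows every compact $H$ and every $p$, including $p=2$ and ramified primes. Passing from unipotent level to Borel level is what gives vanishing at finite level. In particular, the codimension bound of [CGJ] improves to $\mathcal W^i=0$ for $i<d$. Theorem C(1)–(3) has no condition on the prime, the weight or the residual eigensystem.

I make no new claim about the Galois representations of [TU]. For non-Borel parabolics, Theorem B gives only the stated range.

The overall strategy, a Leray spectral sequence over $\mathscr F/H$, comes from [CGH+, CGJ]. The role of $\mathfrak n_x$ is suggested by the geometric Sen theory of Pan and Rodríguez Camargo. The new step is a bound on each fibre of the period map. We prove it at single points (§3), and then spread it over the Igusa variety and across its boundary (§4).

## 2. Conventions and cited tools

Let $\mathfrak m\subset\mathcal O_C$ be the maximal ideal. We write $M\approx0$ if $\mathfrak mM=0$. For a profinite group $\Pi$ acting on a ring $R$, an $(R,\Pi)$-module is an $R$-module with a smooth semilinear action. The completed residue field at a point $z$ is $\mathcal H(z)$.

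**(F1) Orbits.** Let $\Pi$ act on a profinite set $\Sigma$, and let $M$ be a $(C^\infty(\Sigma,\mathbb F_p),\Pi)$-module. Then $H^i(\Pi,M)$ is a sheaf on $\Sigma/\Pi$ with stalks $H^i(\Pi_s,M_s)$. This is Shapiro's lemma together with a filtered colimit.

**(F2) Almost purity.** Let $L'/L$ be a Galois extension of henselian rank one valued fields containing $\bar{\mathbb Q}_p$, with $\hat L$ perfectoid. Every $(\mathcal O_{L'}/p,\mathrm{Gal}(L'/L))$-module has almost zero higher cohomology. Every $\mathcal O_L/p$-module $M$ is almost the module of invariants of $M\otimes\mathcal O_{L'}$.

**The ambient variety.** Choose an imaginary quadratic field in which $p$ splits. Embed $G_1\subset\mathrm{GSp}_{2n}\subset\tilde G=\mathrm{GU}(n,n)$ with $n\ge2$, compatibly with the Shimura data. Fix a principal tame level at least $3$ for $\tilde G$. Let $S_m\subset S_m^*$ be the Shimura variety of full level $p^m$ and its minimal compactification. Their limits $\mathcal S\subset\mathcal S^*$ over $C$ are perfectoid.

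Let $V$ be the standard representation of $\tilde G$, viewed over $\mathbb Q_p$. The equivariant period map $\pi:\mathcal S^*\to\tilde{\mathscr F}$ records the Hodge–Tate subspace of $V$. On the Shimura varieties of $G_1$ it takes values in $\mathscr F\subset\tilde{\mathscr F}$ [CS17, Theorem 2.1.3].

**(F3) Perfectoid towers** [Sc15; BS22, Theorems 7.4 and 10.11; HJ, §5]. The limit of a tower finite over $(S^*_m)$ is perfectoid. Each point of the Berkovich space of $\tilde{\mathscr F}$ has a basis of affinoid neighbourhoods whose preimages in this limit are affinoid perfectoid. The boundary in such a preimage is affinoid perfectoid, and restriction of power-bounded functions to it is almost surjective.

In §§3–4, $H\subset\tilde G(\mathbb Z_p)$ is a closed torsion-free subgroup, with Zariski closure $\mathbf H\subset\mathrm{GL}(V)$. For a point $x$ of $\tilde{\mathscr F}$, viewed as a subspace of $V$ over its residue field, put
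$$e(x)=\dim\big(\operatorname{Lie}\mathbf H\cap\operatorname{Hom}(V/x,x)\big).$$

## 3. The bound at a point

We use a criterion of He [He, Theorem 1.8]. A henselian rank one valued field $L'\supset\bar{\mathbb Q}_p$ of finite transcendence degree has perfectoid completion if its Faltings extension is spanned by Galois invariants. The connecting map of that extension sends $d\log u$ to the Kummer class of $u$. It therefore suffices to find elements $u_j$ whose differentials span the Kähler differentials of $L'/\mathbb Q_p$ and whose Kummer classes vanish in $H^1(G_{L'},\widehat{\overline{L'}}(1))$.

**Proposition 1.** Let $z$ be a rank one point of $\mathcal S$, let $x=\pi(z)$, and let $H'\subset H$ be a closed subgroup fixing $z$. Then $H^i(H',M)\approx0$ for $i>e(x)$ and every $(\mathcal O_{\mathcal H(z)}/p,H')$-module $M$.

*Proof.* Let $L_\infty$ be the henselization of the residue field of the scheme $\varprojlim S_{m,\bar{\mathbb Q}_p}$ at the image of $z$. Its completion is the perfectoid field $\mathcal H(z)$. The tower is étale, so $H'$ acts faithfully on $L_\infty$. Put $L=L_\infty^{H'}$ and $\Omega=\widehat{\bar L}$. The field $L$ is henselian of finite transcendence degree, and $G_L$ acts on the Tate module $V$ through $\rho:G_L\to H'$.

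Fix $\mathbb Z_p(1)\cong\mathbb Z_p$. Choose étale coordinates $u_1,\dots,u_D$ on $S_0$ near the image of $z$, with $|u_j(z)|=1$. Let $\kappa_j:G_L\to\mathbb Z_p$ be their Kummer characters. Number them so that $\kappa_1,\dots,\kappa_r$ form a basis of their $\hat L$-span in $H^1(G_L,\Omega)$.

**Step 1: vanishing for $i>r$.** Let $L'=L(u_1^{1/p^\infty},\dots,u_r^{1/p^\infty})$. Every $\kappa_j$ vanishes in $H^1(G_{L'},\Omega)$, so $\hat L'$ is perfectoid by He's criterion. Put $M'=M\otimes_{\mathcal O_{L_\infty}}\mathcal O_{\bar L}$. By (F2) there are almost isomorphisms
$$R\Gamma(H',M)\cong R\Gamma(G_L,M')\cong R\Gamma\big(\mathrm{Gal}(L'/L),M'^{G_{L'}}\big).$$
The last Galois group is a closed subgroup of $\mathbb Z_p^r$. This proves the vanishing for $i>r$.

**Step 2: $r\le e(x)$.** Let $\mathcal E=\operatorname{Lie}\mathcal A\oplus\omega_{\mathcal A^\vee}$ be the graded de Rham homology of the universal abelian variety over $L$. Let $\theta_j:\omega_{\mathcal A^\vee}\to\operatorname{Lie}\mathcal A$ be the Kodaira–Spencer map along $u_j\partial/\partial u_j$. The $\theta_j$ are linearly independent.

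Take $\mathrm{gr}^0$ of the relative de Rham comparison isomorphism [Sc13, §§6–8; CS17, §2.2]. At our point it is a $G_L$-equivariant isomorphism
$$\Phi:\mathcal E\otimes_L\Omega[y_1,\dots,y_D]\to V\otimes\Omega[y_1,\dots,y_D],\qquad \sigma y_j=y_j+\kappa_j(\sigma).$$
It carries $\operatorname{Lie}\mathcal A$ to $x$, and compatibility with connections reads $\partial\Phi/\partial y_j=-\Phi\theta_j$. Since $\theta_i\theta_j=0$, we get
$$\Phi=\Big(1+\sum_j y_j\nu_j\Big)\Phi(0),$$
where the $\nu_j=-\Phi(0)\theta_j\Phi(0)^{-1}$ are linearly independent in $\operatorname{Hom}(V/x,x)$.

For $j>r$, write $\kappa_j(\sigma)=\sum_{i\le r}a_{ji}\kappa_i(\sigma)+\sigma b_j-b_j$ with $a_{ji}\in\hat L$ and $b_j\in\Omega$. The substitution $y_j\mapsto\sum_i a_{ji}y_i+b_j$ is equivariant. It turns $\Phi$ into a matrix
$$\Psi=\Big(1+\sum_{i\le r}y_i\nu_i'\Big)\Psi(0),\qquad \nu'_i=\nu_i+\sum_{j>r}a_{ji}\nu_j,$$
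which satisfies $\sigma(\Psi)=\rho(\sigma)^{-1}\Psi$.

Every $G_L$-invariant element of $\Omega(y_1,\dots,y_r)$ is constant, by the following Kolchin–Ostrowski argument. Write it in lowest terms, with denominator monic for a graded monomial order. Then numerator and denominator are invariant. If one were nonconstant, differentiating it would give an invariant polynomial of degree exactly one. That is a nontrivial $\hat L$-linear relation among $\kappa_1,\dots,\kappa_r$ in $H^1(G_L,\Omega)$, which is impossible.

The image of $\Psi$ in the $\mathbb Q_p$-variety $\mathbf H\backslash\mathrm{GL}(V)$ is invariant, hence constant. Thus $1+\sum y_i\nu'_i\in\mathbf H$. The $\nu'_i$ are therefore $r$ independent elements of $\operatorname{Lie}\mathbf H\cap\operatorname{Hom}(V/x,x)$. ∎

## 4. The bound on a fibre

### 4.1 The fibre and its symmetries

Fix a rank one point $x$ of $\tilde{\mathscr F}$ with nonempty fibre. Let $C'$ be the completed algebraic closure of $\mathcal H(x)$. Put $R=\mathcal O_{C'}/p$ and $k=\bar{\mathbb F}_p\subset\mathcal O_C/p$.

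Let $\Pi$ be the group of pairs consisting of an element of the stabilizer $H_x$ and a continuous extension to $C'$ of its action on $\mathcal H(x)$. With the topology of pointwise convergence it is a profinite extension
$$1\to G_{\mathcal H(x)}\to\Pi\to H_x\to1.$$
It has finite $p$-cohomological dimension. Indeed, $H_x$ is a torsion-free $p$-adic Lie group, and $\mathcal H(x)$ is the completion of a field of finite transcendence degree over $C$. The group $\Pi$ acts continuously on the perfectoid $C'$-algebra $A$ of functions on the geometric fibre of $\pi$ at $x$.

By [SW, Theorem B], $x$ defines a $p$-divisible group $\mathbb X/\mathcal O_{C'}$ with $\tilde G$-structure, on which $\Pi$ acts semilinearly. By [SW, Theorem 5.1.4] there is an isogeny $\mathbb X_R\to\mathbb X_0\otimes_kR$ with $\mathbb X_0$ defined over $k$. Since $p$ splits, $\mathbb X$ is the product of a $p$-divisible group and its dual. So the isogeny can be chosen to respect the $\tilde G$-structure up to a scalar. Let $\mathcal G$ be the group scheme of automorphisms of $\mathbb X_0$ with its $\tilde G$-structure.

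We use the following results of Caraiani–Scholze [CS24, §§2–4, especially Theorem 4.1.1]. For the equality $P=\mathcal O(\mathrm{Ig})$, which uses $n\ge2$, see also [Zh, §9].

**(I1)** The Igusa variety $\mathrm{Ig}$ of $\mathbb X_0$ is a perfect $k$-scheme and a $\mathcal G$-torsor over a smooth variety, the leaf. Its partial minimal compactification is $\operatorname{Spec}P$, where $P=\mathcal O(\mathrm{Ig})$.

**(I2)** The moduli-theoretic map from the canonical lift of $\mathrm{Ig}$ to the fibre extends to the minimal compactifications, taking boundary to boundary. It identifies $A^\circ$ with $W(P)\hat\otimes_{W(k)}\mathcal O_{C'}$. In particular $A^\circ/p=P\otimes_kR$.

The ring $\mathcal O(\mathbb X[p^m])$ is a lattice in the $C'$-valued functions on a finite set. Hence $\Pi$ acts smoothly on its reduction modulo $p$. So an open subgroup $\Pi_1$ preserves the kernel of our isogeny. It then acts on $\mathbb X_0\otimes R$ through a cocycle
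$$c:\Pi_1\to\mathcal G(R).$$
Put $\mathcal G(m)=\ker(\mathcal G\to\operatorname{Aut}\mathbb X_0[p^m])$. By smoothness again, for each $m$ the cocycle takes some open subgroup into $\mathcal G(m)(R)$.

Through $c$, every representation $W$ of $\mathcal G$ gives an $(R,\Pi_1)$-module $W\otimes_kR$. For $W=P$ this is the given action on $A^\circ/p$. Indeed, $\mathrm{Ig}\otimes R$ classifies abelian schemes up to $p$-power isogeny with a quasi-isogeny of their $p$-divisible group to $\mathbb X_R$ [CS17, Lemma 4.3.4], and both actions are transport of structure.

### 4.2 The group scheme

Let $\mathcal G_m\subset\mathcal G$ be defined by the ideal $\{a:a^{p^m}=0\}$. It is the image of the relative Frobenius $\mathcal G^{(p^{-m})}\to\mathcal G$, hence a subgroup.

**Lemma 2.** The group scheme $\mathcal G/\mathcal G(m)$ is finite, and $\mathcal G(m)\subset\mathcal G_m$.

*Proof.* The quotient is a closed subgroup of $\operatorname{Aut}\mathbb X_0[p^m]$, so it is of finite type. Its points over algebraically closed fields come from the finite set $\operatorname{End}(\mathbb X_0)/p^m$. Hence it is finite.

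A point of $\mathcal G(m)$ over any $k$-algebra has the form $\gamma=1+p^m\beta$. Let $\mathrm{Fr}^m:\mathbb X_0^{(p^{-m})}\to\mathbb X_0$ be Frobenius. It divides $p^m$, so $\gamma'=\mathrm{Fr}^{-m}\gamma\,\mathrm{Fr}^m$ is an endomorphism. The same holds for $\gamma^{-1}$, so $\gamma'$ is an automorphism. Functoriality of Frobenius gives $\gamma'^{(p^m)}=\gamma$. ∎

Thus $\mathcal G$ is a limit of finite group schemes. Consequently $\operatorname{Spec}P\to\operatorname{Spec}P^{\mathcal G}$ is integral, and its fibres are orbits.

Call $f\in P^{\mathcal G}$ *cuspidal* if it vanishes on the boundary. The cuspidal elements cut out the boundary. Since $P$ is perfect, their roots $f^{1/p^m}$ generate the radical ideal $J\subset P$ of the boundary.

For cuspidal $f$, the scheme $\operatorname{Spec}P[1/f]$ is a $\mathcal G$-torsor over an open subset of the leaf. That subset is affine, because it has an integral surjective affine cover. By flat descent, $P[1/f]$ is an injective representation of $\mathcal G$.

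### 4.3 Spreading out from a generic point

**Lemma 3.** Let $\Pi'\subset\Pi_1$ be open and let $M$ be an $(R,\Pi')$-module. Then $H^i(\Pi',M\otimes_k\mathcal O(\mathcal G))\approx0$ for $i>e(x)$.

*Proof.* Let $\kappa$ be the function field of a component of the leaf, and let $\operatorname{Spec}P_\kappa$ be the fibre of $\mathrm{Ig}$ over it. This is a profinite set of points $s$, whose local rings $P_s$ are perfect fields algebraic over $\kappa$. The torsor is trivial over $\bar\kappa$, so
$$H^i(\Pi',M\otimes_kP_\kappa)\otimes_\kappa\bar\kappa\cong H^i(\Pi',M\otimes_k\mathcal O(\mathcal G))\otimes_k\bar\kappa.\tag{1}$$

The ring $R^{\Pi'}$ is local with nil maximal ideal, and $k$ is algebraically closed. So the non-nilpotent elements of $R^{\Pi'}\otimes_k\kappa$ form a multiplicative set $\Sigma$.

Each element of $\Sigma$ acts injectively on $M'\otimes_k\bar\kappa$, for every $R^{\Pi'}$-module $M'$. To see this, put its coefficients in an Artinian local $k$-subalgebra of $R^{\Pi'}$, with residue field $k'$. Filter $M'$ by powers of the maximal ideal of that subalgebra, and use that $k'\otimes_k\bar\kappa$ is a domain.

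By (1), it now suffices to prove $H^i(\Pi',\Sigma^{-1}(M\otimes P_\kappa))\approx0$. By (F1), it suffices to prove the same for each stabilizer $\Pi'_s$ acting on a module over $\Sigma^{-1}(P_s\otimes R)$.

Since $P_s\otimes R$ is integral over $\kappa\otimes R^{\Pi'}$, this last ring is the localization of $P_s\otimes R$ at its unique minimal prime. It therefore equals $\mathcal O_{L_s}/p$, where $L_s$ is the completed residue field of $A$ for the Gauss norm on $W(P_s)\hat\otimes\mathcal O_{C'}$.

This point of the fibre lies over a rank one point $z\in\mathcal S$. The field $L_s$ is the completion of the compositum $\mathcal H(z)\cdot\overline{\mathcal H(x)}$. The kernel of $\Pi'_s\to H$ is a closed subgroup of the Galois group of this compositum over the perfectoid field $\mathcal H(z)$. By (F2) it has almost no higher cohomology. The image of $\Pi_s'$ in $H$ fixes $z$, so Proposition 1 finishes the proof. ∎

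### 4.4 Crossing the boundary

The next argument is modelled on the Hochster–Huneke construction of test elements.

**Lemma 4.** For cuspidal $f$ there is an integer $a\ge1$ with the following property. Let $W$ be a finite-dimensional representation of $\mathcal G$, let $0\ne w\in W^{\mathcal G}$, and let $m\ge0$. Then some $\mathcal G_m$-equivariant linear map $W\to P$ sends $w$ to $f^{a/p^m}$.

*Proof.* Let $b(W)$ be the least $b\ge0$ such that some $\mathcal G$-map $W\to P$ sends $w$ to $f^b$. It exists: use injectivity of $P[1/f]$ and clear denominators, noting that $fP$ embeds in $P[1/f]$.

Let $W^{(m)}$ be the $m$-th Frobenius twist. If $\phi:W^{(m)}\to P$ is $\mathcal G$-equivariant, then
$$v\mapsto\phi(v\otimes1)^{1/p^m}\tag{2}$$
is a $\mathcal G_m$-equivariant map $W\to P$. Indeed, its failure of equivariance lies in the kernel of the $p^m$-th power map on $P\otimes\mathcal O(\mathcal G)$. As $P$ is perfect, this kernel is $P$ tensored with the ideal of $\mathcal G_m$.

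Let $b_1=b(\mathcal O(\mathcal G/\mathcal G_1))$, taken with the vector $1$. This representation is finite-dimensional by Lemma 2.

Apply (2) with $m=1$, and multiply by a power of the $\mathcal G_1$-invariant element $f^{1/p}$. We get a $\mathcal G_1$-map $W\to P$ sending $w$ to $f^{b'}$, where $b'=\lceil b(W^{(1)})/p\rceil$. By Frobenius reciprocity it corresponds to a $\mathcal G$-map $W\to P\otimes\mathcal O(\mathcal G/\mathcal G_1)$ sending $w$ to $f^{b'}\otimes1$. Compose with the map defining $b_1$ and with multiplication in $P$. This gives
$$b(W)\le b_1+\lceil b(W^{(1)})/p\rceil .$$

The matrix coefficients of $W$, in a basis containing $w$, lie in a finite-dimensional $\bar{\mathbb F}_p$-algebra. They therefore generate a finite ring. So the pairs $(W^{(m)},w)$ fall into finitely many isomorphism classes. The maximum $b^*$ of the $b(W^{(m)})$ satisfies $b^*\le b_1+(b^*+1)/2$.

Hence $b^*\le a:=2b_1+1$, a bound independent of $W$. Now apply (2). ∎

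Let $A'$ be a perfectoid $A$-algebra with a compatible continuous action of $\Pi$. Put $\mathcal B=A'^\circ/p=A'^{\flat\circ}/p^\flat$. Let $I\subset A'^{\flat\circ}$ be the ideal of functions vanishing on the preimage of the boundary, and put $\mathcal I=I/p^\flat\subset\mathcal B$.

**Proposition 5.** We have $H^i(\Pi,\mathcal I)\approx0$ for $i>e(x)$.

*Proof.* **Step 1: two properties of $\mathcal I$.** The ideal $I$ is radical in a perfect ring, so $I\otimes^{\mathbb L}I=I$ by [BS17, Lemma 3.16]. Hence
$$\mathcal I\otimes^{\mathbb L}_{\mathcal B}\mathcal I=\mathcal I.\tag{3}$$

The completion of $A'^{\flat\circ}/JA'^{\flat\circ}$ is perfect. By (I2), its generic fibre lies in the boundary. So $I$ maps into its $p^\flat$-power torsion, which is almost zero by perfectness. Therefore
$$\mathfrak m\mathcal I\subset J\mathcal B.\tag{4}$$

**Step 2: elements that kill cohomology.** Call $g\in\mathcal B$ *good* if every sufficiently small open $\Pi'\subset\Pi$ fixes $g$ and satisfies $gH^i(\Pi',\mathcal I)\approx0$ for all $i>e(x)$. The action on $\mathcal B$ is smooth, so the good elements form an ideal.

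We claim that $f^{a/p^m}$ is good, for $f$ and $a$ as in Lemma 4. Take $\Pi'$ with $c(\Pi')\subset\mathcal G_m(R)$, which Lemma 2 allows. Let $\xi\in\mathfrak mH^i(\Pi',\mathcal I)$.

By Lemma 3, $\xi$ dies in $H^i(\Pi',\mathcal I\otimes\mathcal O(\mathcal G))$. So it dies in $H^i(\Pi',\mathcal I\otimes W)$ for some finite-dimensional subrepresentation $W\ni1$. Lemma 4 gives a $\Pi'$-map $\mathcal I\otimes W\to\mathcal I$ whose restriction to $\mathcal I\otimes1$ is multiplication by $f^{a/p^m}$. Thus $f^{a/p^m}\xi=0$, proving the claim.

These elements generate $J$. By (4), every element of $\mathfrak m\mathcal I$ is good.

**Step 3: the top degree.** Suppose that some open $\Pi'$ and some $i>e(x)$ have $H^i(\Pi',\mathcal I)\not\approx0$. Choose such a pair with $i$ maximal, using finite cohomological dimension.

Choose a left resolution $\mathcal L_\bullet\to\mathfrak m\mathcal I$ by direct sums of modules $\mathcal B[\Pi'/\Pi'']$ with $\Pi''$ open. Begin with
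$$\mathcal L_0=\bigoplus_{g\in\mathfrak m\mathcal I}\mathcal B[\Pi'/\Pi_g],\qquad [1]\mapsto g,$$
where $\Pi_g$ is small enough to witness that $g$ is good. By (3), the complex $\mathcal I\otimes_{\mathcal B}\mathcal L_\bullet\to\mathcal I$ is almost a resolution.

By Shapiro's lemma and maximality of $i$, its terms have almost no cohomology above degree $i$. Dimension shifting, which terminates by finite cohomological dimension, shows that
$$\bigoplus_gH^i(\Pi_g,\mathcal I)\to H^i(\Pi',\mathcal I),\qquad(\xi_g)\mapsto\sum_g\operatorname{cores}(g\,\xi_g)$$
is almost surjective. By Step 2 this map is almost zero, a contradiction. ∎

## 5. Proof of Theorem A

Write $|X|$ for the Berkovich space of a variety $X$ over $C$.

**Lemma 6.** Let $H\subset\tilde G(\mathbb Z_p)$ be closed, and let $X\subset\tilde{\mathscr F}$ be a closed $H$-stable subvariety. Then $|X|/H$ has cohomological dimension at most $\dim X$.

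*Proof.* Use the Plücker embedding with an $H$-invariant norm. For a homogeneous polynomial $f$ and $\epsilon>0$, consider the function
$$x\mapsto\log\max\big(\epsilon,\ |f(x)|/\|x\|^{\deg f}\big).$$
These functions separate points, and each has a finite $H$-orbit.

By the Bieri–Groves theorem, a finite $H$-stable family of them maps $|X|$ into a finite union of polyhedra of dimension at most $\dim X$. The group $H$ acts on the image by permuting coordinates, so the quotient of the image also has covering dimension at most $\dim X$. The compact Hausdorff space $|X|/H$ is the inverse limit of these quotients. ∎

**Reduction to a connected tower.** The limit in Theorem A is $H^i_c(Y_{K_0},\mathcal V\otimes C^\infty(\Sigma,\mathbb Z))$. Here $\Sigma$ is the quotient of $K_0/H$ by the closure of $Z(\mathbb Q)\cap K^pK_0$.

For a finite cover $f$ of a component, the trace $f_*f^*\mathcal V\to\mathcal V$ is onto. We argue by descending induction on $i$, for all $\mathcal V$ at once. This lets us replace a component by $\Gamma\backslash\mathcal D$, where $\Gamma$ is a sufficiently small arithmetic subgroup of the simply connected cover of $G^{\rm ad}$. By dévissage we may then take $\mathcal V=\mathbb F_p$.

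We arrange that the $p$-adic closure $\bar\Gamma$ is torsion-free and embeds in $\tilde G(\mathbb Z_p)$. We also arrange that $\Gamma$ lies in the tame level chosen for $\tilde G$.

Localizing over $\bar\Gamma\backslash\Sigma$ as in (F1), we may replace $\Sigma$ by a single orbit $\bar\Gamma/H'$. The adjoint image of $H'$ lies in a conjugate of that of $H$. Since $\delta$ is monotone and invariant under conjugation, we may rename $H'$ as $H$.

For open $K\subset\bar\Gamma$, put $X_K=(\Gamma\cap K)\backslash\mathcal D$. We must bound $\varinjlim_{K\supset H}H^i_c(X_K,\mathbb F_p)$.

**Passage to the period map.** The variety $X_K$ is finite over $S_0$. Let $j:X_K\to X_K^*$ be its inclusion in the normalization of $S_0^*$. Let $\mathcal X_H^*$ and $\mathcal X^*$ be the limits, as diamonds, over $K\supset H$ and over all $K$ respectively. Put $\mathcal M=j_!(\mathcal O^+/p)$.

By the primitive comparison theorem [Sc13b, Theorem 3.13] and passage to the limit, there is an almost isomorphism
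$$\varinjlim_{K\supset H}H^i_c(X_K,\mathbb F_p)\otimes\mathcal O_C/p\ \cong\ H^i_{\text{ét}}(\mathcal X^*_H,\mathcal M).\tag{5}$$
By (F3), $\mathcal X^*$ is perfectoid. Its period map $\pi$ lands in $\mathscr F$, by density of the interior. It induces a continuous map $q$ from $\mathcal X_H^*$ to $|\mathscr F|/H$.

**The stalks.** Let $\mathcal U\subset\mathcal X^*$ be quasi-compact, open and $H$-stable, with image $\mathcal U_H\subset\mathcal X^*_H$. There is a spectral sequence
$$H^a(H,H^b(\mathcal U,\mathcal M))\Rightarrow H^{a+b}(\mathcal U_H,\mathcal M).$$
It is the colimit of the Hochschild–Serre sequences at finite level. These exist because the covers are étale wherever $\mathcal M$ has nonzero stalks.

Let $\mathcal U$ shrink to $\pi^{-1}(Hx)$, for $x\in|\mathscr F|$. The orbit $Hx$ is profinite, so Shapiro's lemma gives
$$H^a\big(H_x,(R^b\pi_*\mathcal M)_x\big)\Rightarrow(R^{a+b}q_*\mathcal M)_{Hx}.$$
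By (F3), the stalk $(R^b\pi_*\mathcal M)_x$ is almost zero for $b>0$. For $b=0$ it is almost the boundary ideal, modulo $p$, of the affinoid perfectoid fibre.

Let $A'$ be the ring of the base change of this fibre to $C'$. This base change is a pro-finite-étale $G_{\mathcal H(x)}$-torsor. By almost purity, the stalk is almost $R\Gamma(G_{\mathcal H(x)},\mathcal I)$. Hence $(R^bq_*\mathcal M)_{Hx}$ is almost $H^b(\Pi,\mathcal I)$. By Proposition 5 it is almost zero for $b>e(x)$.

**Conclusion.** The space $\operatorname{Lie}G_1\cap\operatorname{Hom}(V/x,x)$ is the nilradical of the parabolic fixing $x$. So $e(x)\le\dim(\mathfrak h\cap\mathfrak n_x)$.

Thus $R^bq_*\mathcal M$ is almost supported on $|\mathscr F_b|/H$, where $\mathscr F_b$ is the closed subvariety $\{x:\dim(\mathfrak h\cap\mathfrak n_x)\ge b\}$. If it is nonempty, then $b+\dim\mathscr F_b\le\delta(\mathfrak h)$.

By Lemma 6 and the Leray spectral sequence, both sides of (5) are almost zero for $i>\delta(\mathfrak h)$. The left side is a free $\mathcal O_C/p$-module, so it vanishes.

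Finally, let $\mathfrak b$ be a Borel subalgebra with nilradical $\mathfrak u$. For the Killing form, $\mathfrak b\cap\mathfrak n_x=(\mathfrak u+\mathfrak p_x)^\perp$. Its dimension is the codimension of the Schubert cell through $x$. There are finitely many cells, so $\delta(\mathfrak b)=d=\delta(0)$. ∎

## 6. Hida theory

**Proof of Theorem B.** Work over $C$, and let $\mathfrak b$ be a Borel subalgebra of the parabolic subalgebra $\mathfrak q$ of $Q$. Every element of $\mathfrak q$ is $Q$-conjugate into $\mathfrak b$. So the variety defining $\delta(\mathfrak q)$ is the union of the $Q$-translates of the Borel-stable variety defining $\delta(\mathfrak b)$. Hence $\delta(\mathfrak q)\le d+\ell$.

At every level $K(c)$ we have $U=\sum_{n\in N_0/tN_0t^{-1}}nt$. At level $K(c+1)$ this operator factors through level $K(c)$. So pullback is an isomorphism on ordinary parts, with or without supports. This is Hida's lemma [TU, Lemma 3.1].

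Therefore $H^i_{c,\rm ord}(Y_K,\mathcal V)$ injects into $\varinjlim_cH^i_c(Y_{K(c)},\mathcal V)$. Since $\bigcap_c K(c)=M_0N_0$, Theorem A shows that this limit vanishes for $i>d+\ell$.

Under Poincaré duality, $U$ is adjoint to $[Kt^{-1}K]$. This is an operator of the same kind for the opposite parabolic and the module $\mathcal V^\vee$. The statement for $H^i_{\rm ord}$ follows. ∎

**Proof of Theorem C.** A finite $\Lambda$-module $D$ is a coefficient module at level $K(c)$ for $c\gg0$, with $t$, $N_0$ and $\bar N_c$ acting trivially. Let $h^i(D)$ be its ordinary cohomology, which does not depend on $c$. Extend $h^i$ to discrete torsion modules by colimits. Define $h^i_c$, $h^i_\partial$ and $h^i_!$ in the same way. By Shapiro's lemma, their values on $\Lambda^\vee$ are $\mathcal W^i$, $\mathcal W^i_c$, $\mathcal W^i_\partial$ and $\mathcal W^i_!$.

Theorem B gives $h^i=0$ for $i<d$ and $h^i_c=0$ for $i>d$. Hence
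$$h^d\text{ is left exact and }h^d_c\text{ is right exact.}\tag{6}$$

For $c\gg0$, projection to the $N$-coinvariants is a map of coefficient modules $\mathcal V_\chi/\varpi^n\to(\mathcal O/\varpi^n)(\chi)$. The rescaled $t$ is nilpotent on its kernel. So it induces Hecke-equivariant isomorphisms on all ordinary parts. This is Hida's independence of the weight.

(1) Let $D$ have finitely generated dual. Applying (6) to the dual of a presentation gives
$$h^d(D)=\operatorname{Hom}_\Lambda(D^\vee,\mathcal W^d).$$
Taking $D=(E/\mathcal O)(\chi)$ gives exact control. Taking $D$ finite and using topological Nakayama gives finite generation.

(2) The vanishing of $H^{d-1}_{\rm ord}(\mathcal V_\chi/\varpi)$ makes $H^d_{\rm ord}(\mathcal V_\chi)$ torsion-free. By passage to the limit, $H^{d+1}_{c,\rm ord}(\mathcal V_\chi)=0$. So reduction is onto on $H^d_{c,\rm ord}$, and hence on interior cohomology.

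(3) A nonzero element of $\Lambda_1$ acts surjectively on $\Lambda^\vee$. By (6) it acts surjectively on $\mathcal W^d_c$, hence on the quotient $\mathcal W^d_!$. Thus $\mathbf M$ is torsion-free, and it is finite by (1). The same then holds for $\mathbf h\subset\operatorname{End}_\Lambda(\mathbf M)$.

By (6), $H^d_{!,\rm ord}(\mathcal V_\chi/\varpi^n)$ embeds in $\mathcal W^d_!$. So $\mathbf T$ acts on it through $\mathbf h$. Letting $n$ grow, the same holds for $H^d_{!,\rm ord}(\mathcal V_\chi)$.

Given an eigensystem, choose a minimal prime $\mathfrak r$ of $\mathbf h$ inside its kernel, and put $\mathbf J=\mathbf h/\mathfrak r$. The ideal $\mathfrak r$ consists of zero divisors, so $\mathfrak r\cap\Lambda_1=0$.

Let $\mathfrak P$ be a prime of $\mathbf h$ above an arithmetic weight $\chi'$, with residue field $\kappa(\mathfrak P)$. Since $\mathbf M$ is finite and faithful, $\mathbf M\otimes_{\mathbf h}\kappa(\mathfrak P)\neq0$. By (1) this space is a quotient of the $E$-dual of $H^d_{\rm ord}(\mathcal V_{\chi'})\otimes E$. So the eigensystem of $\mathfrak P$ occurs there.

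(4) Localize at $\mathfrak a$, and let $D$ have finitely generated dual. Resolving $D$ by finite sums of $\Lambda^\vee$ gives a spectral sequence
$$\operatorname{Ext}^a_\Lambda(D^\vee,\mathcal W^b_\partial)\Rightarrow h^{a+b}_\partial(D).$$
By hypothesis each $\mathcal W^b_\partial$ is injective, so each $h^b_\partial$ is exact. Now
$$h^d_!=\ker(h^d\to h^d_\partial)=\operatorname{coker}(h^{d-1}_\partial\to h^d_c).$$
By (6), the first description is left exact and the second is right exact. Hence $h^d_!(D)=\operatorname{Hom}_\Lambda(D^\vee,\mathcal W^d_!)$, and this functor is exact. The formula gives exact control, and exactness gives projectivity of $\mathbf M_{\mathfrak a}$. ∎
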